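\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[text={33pc,605pt},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\mD}{\mathrm D}
\newcommand{\md}{\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
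\newcommand{\var}[2]{\|#1\|_{#2\text{-}\mathrm{var}}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Rough walks via bounded potentials]{A Short Proof of the Invariance Principles for Rough Walks in Random Conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the annealed and quenched invariance principles of B\"aumler, Berger, Orenshtein and Slowik for random walks in random conductances in the $p$-variation rough path topology. Degenerate conductances and long-range jumps are included. The proof counts oscillations one scale at a time. At scale $\de$ the corrector is replaced by the nearest gradient of a function bounded by $\de$, and the variational inequality of this projection controls what is left. We use neither backward martingales nor the known $p$-variation inequalities for martingales and their integrals. In the quenched theorem, two moments of the stationary potential suffice. In a last section, which is not needed for the rest, we iterate the projection and remove the hypothesis of a stationary potential altogether.
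\end{abstract}

\maketitle

\section{Introduction}

The aim of this note is to derive the rough path invariance principles for the random conductance model from second moment computations and one projection in a Hilbert space. The two theorems in question, one annealed and one quenched, are due to B\"aumler, Berger, Orenshtein and Slowik \cite{BBOS}. They state that the rescaled walk and its It\^o iterated integral converge in $p$-variation, for every $p>2$, to a Brownian rough path with an explicit correction at the second level. We prove both in their original generality.

A bounded path has finite $p$-variation for all $p>2$ if it makes $O(\de^{-2})$ oscillations of size $\de$. In such a count an error bounded by $\de$ is harmless, and one may decompose the walk differently for each $\de$. We therefore replace the corrector by the nearest gradient of a function bounded by $\de$. The inequality characterizing this nearest point says that the remaining drift is $O(1/\de)$ in $L^1$ (Proposition~\ref{prop:bounded}), and such a drift needs time $\de^2$ to produce one oscillation. At the second level, a summation by parts leaves one more additive functional, which the same projection handles. If the corrector has a stationary potential, as the quenched theorem assumes, that potential serves at all scales and the ergodic theorem does the rest.

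The annealed invariance principle for the walk alone goes back to Kipnis and Varadhan \cite{KV} and to De Masi, Ferrari, Goldstein and Wick \cite{DFGW}. Deuschel, Orenshtein and Perkowski \cite{DOP} lifted it to rough paths for i.i.d.\ uniformly elliptic nearest-neighbor conductances. The only proof we know in the general case is that of \cite{BBOS}. It splits the iterated integral into four martingale and corrector terms, and treats them with L\'epingle's inequality \cite{Le}, the limit theorem for lifted martingales of Chevyrev and Friz \cite{CF}, and the estimates for martingale transforms of Friz and Zorin-Kranich \cite{FZK}. Its annealed part also requires a forward--backward representation of iterated integrals. None of these tools is needed here. Apart from textbook facts on martingales and weak convergence, we use only ergodic theorems, the martingale central limit theorem and the Kurtz--Protter theorem.

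Several of our steps have a history. Bounding variations by counting oscillations between stopping times is a classical method; see Pisier and Xu \cite{PX}, Bourgain \cite{Bo} and Manstavi\v cius \cite{Ma}. Kova\v c and Zorin-Kranich \cite{KZK} applied it to iterated sums, and Lemma~\ref{lem:count} is an elementary relative of their jump inequality. Kelly and Melbourne \cite{KM} computed the effect of a coboundary on an iterated sum by summation by parts. The final interpolation is that of Friz and Zhang \cite{FZ}, and the plan of treating both laws by one criterion is taken from \cite{BBOS}. Our projection is an obstacle problem. Another obstacle problem was recently used by Ouyang, Spector and Stockdale \cite{OSS} in place of the Calder\'on--Zygmund decomposition; we have not seen one used for martingale approximation.

\subsection{The model}
Let $d\ge1$. An environment $\om\in\Omega$ assigns a conductance $\om(x,y)=\om(y,x)\in[0,\infty)$ to every pair of distinct points of $\Z^d$, and we put $\om(x,x)=0$. Set
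\[
(\tau_z\om)(x,y)=\om(x+z,y+z),\qquad \mu(\om)=\sum_x\om(0,x).
\]
Clusters are the connected components of the graph of positive conductances. The law $\mathbb P$ of $\om$ is subject throughout to the following hypothesis, which is \cite[Assumption~1.1]{BBOS}.

\begin{assumption}\label{ass}
$\mathbb P$ is stationary and ergodic under $(\tau_z)_{z\in\Z^d}$, there is almost surely exactly one infinite cluster $\cC_\infty$, and $\mathbb E\big[\sum_x\om(0,x)(1+|x|^2)\big]<\infty$.
\end{assumption}

Let $\Omega_0=\{0\in\cC_\infty\}$ and $\PP=\mathbb P(\,\cdot\mid\Omega_0)$. Under the \emph{quenched} law $P_0^\om$, the walk $X$ starts at $0$ and jumps from $x$ to $y$ at rate $\om(x,y)$. The \emph{annealed} law of $(\om,X)$ is $\PP_0=\PP(\md\om)P_0^\om(\md X)$. The corresponding expectations are $\EE$, $E_0^\om$ and $\EE_0$. We write $\om_t=\tau_{X_t}\om$ and use the usual augmentation of the filtration $\sigma(\om,X_s:s\le t)$. The standard facts on non-explosion, stationarity and ergodicity are proved in Lemma~\ref{lem:erg}.

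\subsection{Fields and the corrector}
A \emph{field} is a measurable function $F(\om,x)$ on $\Omega_0\times\Z^d$ with values in a Euclidean space. Matrices carry the Hilbert--Schmidt norm. The local drift of $F$, its mean, and its sum along the walk are
\[
bF(\om)=\sum_x\om(0,x)F(\om,x),\qquad \pi(F)=\EE[bF],\qquad
S^F_t=\sum_{0<u\le t}F(\om_{u-},X_u-X_{u-}).
\]
Sums over time always run over the jump times of $X$. Thus $\pi$ is a finite measure, and we write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\pi)$. We abbreviate $b(|F|^2)$ to $b|F|^2$. The field $\Pi(\om,x)=x$ lies in $L^2(\pi)$, and $X=S^\Pi$. A function $\psi$ on $\Omega_0$ gives two fields,
\[
\mD\psi(\om,x)=\psi(\tau_x\om)-\psi(\om),\qquad
\bar\psi(\om,x)=\tfrac12\big(\psi(\tau_x\om)+\psi(\om)\big).
\]
They are defined $\pi$-a.e., because the ends of an edge of positive conductance lie in the same cluster. For this reason and by stationarity, $\pi$ is invariant under the flip $(\om,x)\mapsto(\tau_x\om,-x)$. A field is \emph{odd} if it changes sign under the flip. For example, $\Pi$ and $\mD\psi$ are odd, and so is the product of an odd field with $\bar\psi$. For odd $F\in L^1(\pi)$ and bounded $\psi$, flip invariance gives
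\begin{equation}\label{eq:ibp}
\pi(F)=0,\qquad \pi(F\cdot\mD\psi)=-2\,\EE[\psi\cdot bF].
\end{equation}

\begin{definition}
The \emph{corrector} $\chi$ is the orthogonal projection of $\Pi$ onto the closure in $L^2(\pi)$ of $\{\mD\psi:\psi\text{ bounded}\}$. We set
\[
\Phi=\Pi-\chi,\qquad \Sigma^2=\pi(\Phi\otimes\Phi),\qquad \Gamma=-\tfrac12\pi(\chi\otimes\chi).
\]
\end{definition}

By \eqref{eq:ibp}, $\chi$ is the only element of this closure for which $b\Phi=0$, and
\begin{equation}\label{eq:Gamma}
\pi(\Pi\otimes\chi)=\pi(\chi\otimes\chi)=-2\Gamma.
\end{equation}
The corrector of \cite{BBOS} is a limit of gradients of bounded local functions and also satisfies $b\Phi=0$. Its restriction to $\Omega_0$ is therefore $\chi$, and the matrices $\Sigma^2$ and $\Gamma$ are the same as there.

\subsection{The rough path topology}
For a function $\Xi=(\Xi_{s,t})$ of two times $s\le t$ in a compact interval, let
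\[
\var{\Xi}{q}=\sup_{t_0<\dots<t_m}\Big(\sum_i|\Xi_{t_{i-1},t_i}|^q\Big)^{1/q},\qquad
\|\Xi\|_\infty=\sup_{s\le t}|\Xi_{s,t}|.
\]
A path $Y$ is identified with its increments $Y_{s,t}=Y_t-Y_s$. We write
\[
I_{s,t}(Y,Z)=\int_{(s,t]}Y_{s,u-}\otimes\md Z_u
\]
for the It\^o iterated integral. A c\`adl\`ag $p$-variation rough path on $[0,T]$ is a c\`adl\`ag pair $(Y,\mathbb Y)$ with $\var{Y}{p}+\var{\mathbb Y}{p/2}<\infty$ that obeys Chen's relation
\begin{equation}\label{eq:chen}
\mathbb Y_{s,t}=\mathbb Y_{0,t}-\mathbb Y_{0,s}-Y_{0,s}\otimes Y_{s,t}.
\end{equation}
The space $\mathcal D_{p\text{-}\mathrm{var}}([0,T])$ of such pairs carries the Skorohod metric built from the distance
\begin{equation}\label{eq:dist}
|Y_0-Y'_0|+\var{Y-Y'}{p}+\var{\mathbb Y-\mathbb Y'}{p/2}^{1/2}.
\end{equation}
That is, one reparametrizes $(Y',\mathbb Y')$ by an increasing bijection $\lambda$ of $[0,T]$, takes the larger of \eqref{eq:dist} and $\sup_t|\lambda(t)-t|$, and takes the infimum over $\lambda$. We only use that this metric is at most \eqref{eq:dist}.

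\section{Main results: convergence of the lifted walk}

Let $X^n_t=n^{-1/2}X_{nt}$, $\X=I(X,X)$ and $\X^n=I(X^n,X^n)$. Let $B$ be a Brownian motion with covariance matrix $\Sigma^2$, which may be degenerate. All our theorems have the following conclusion: for every $p>2$ and $T>0$,
\begin{equation}\label{eq:IP}
(X^n,\X^n)\;\underset{n\to\infty}{\Longrightarrow}\;
\Big(B,\ \big(I_{s,t}(B,B)+(t-s)\Gamma\big)_{s\le t}\Big)
\quad\text{in }\mathcal D_{p\text{-}\mathrm{var}}([0,T]).
\end{equation}

\subsection{The annealed theorem}

\begin{theorem}[\cite{BBOS}]\label{thm:ann}
Under Assumption~\ref{ass}, \eqref{eq:IP} holds under $\PP_0$.
\end{theorem}

\subsection{The quenched theorem}
By a \emph{potential} we mean a measurable $\phi:\Omega_0\to\R^d$ with $\EE[\mu|\phi|^2]<\infty$. By flip invariance, $\mD\phi$ and $\bar\phi$ then lie in $L^2(\pi)$.

\begin{condition}\label{cond}
There is a potential $\phi$ with $\chi=\mD\phi$, $\pi$-almost everywhere.
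\end{condition}

\begin{theorem}\label{thm:que}
Under Assumption~\ref{ass} and Condition~\ref{cond}, \eqref{eq:IP} holds under $P_0^\om$ for $\PP$-a.e.\ $\om$.
\end{theorem}

This contains the quenched theorem of \cite{BBOS}, which assumes in addition that $\EE[\mu|\phi|^{2+\epsilon}]<\infty$ for some $\epsilon>0$. Theorems~\ref{thm:ann} and~\ref{thm:que} are proved in Sections~\ref{sec:key}--\ref{sec:que}. With one more construction, given in Section~\ref{sec:free}, the method yields a stronger statement.

\begin{theorem}\label{thm:free}
Theorem~\ref{thm:que} remains true without Condition~\ref{cond}.
\end{theorem}

We know of no earlier proof of this, even for the walk without its lift. In that form it answers the question, recorded by Barlow, Burdzy and Tim\'ar \cite[Section~1]{BBT}, whether a finite mean of the conductances implies the quenched invariance principle. Their counterexample has infinite mean. The results of Biskup \cite{Bi}, of Andres, Deuschel and Slowik \cite{ADS}, and of Bella and Sch\"affner \cite{BS} for ergodic environments require further moments of the conductances or of their inverses.

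\section{A key lemma for both laws}\label{sec:key}

In this section $P$ is either $\PP_0$ or $P_0^\om$, and $E$ is its expectation. In the quenched applications only countably many fields and functions occur, and $\om$ is fixed outside all the associated null sets. We let $n\to\infty$ along an arbitrary sequence of reals $n\ge1$, so that by scaling it suffices to treat $T=1$. Rescaled processes are thus considered on $[0,1]$, and unscaled ones on $[0,n]$.

For $f\in L^1(\PP)$ put
\[
m_n(f)=\frac1n\,E\int_0^nf(\om_s)\,\md s.
\]
By Lemma~\ref{lem:erg}, $m_n(f)=\EE f$ in the annealed case and $m_n(f)\to\EE f$ in the quenched case. In both cases $m_n(f)$ is bounded over $n\ge1$. The compensation formula for the jumps of a Markov chain states that, for $F\in L^1(\pi)$,
\begin{equation}\label{eq:comp}
S^F_t=N^F_t+\int_0^tbF(\om_s)\,\md s
\end{equation}
with a martingale $N^F$, and that $E|N_n^F|^2=n\,m_n(b|F|^2)$ if $F\in L^2(\pi)$. In particular, $M=S^\Phi$ is a martingale. We measure the two terms of \eqref{eq:comp} together by the \emph{cost} of $F$ at scale $\de$, the function on $\Omega_0$ given by
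\[
c_\de(F)=b|F|^2+\de\,|bF|.
\]

Let $\nu_\de(\Xi)$ be the largest number of disjoint intervals $(s,t]$ with $|\Xi_{s,t}|>\de$. For a potential $\phi$, let $\beta_\de(\phi)$ be the number of jump times $u\le n$ with $|\phi(\om_{u-})|\vee|\phi(\om_u)|>\de$, and let
\[
U^\phi=S^{\Pi\otimes\bar\phi}.
\]
Note that the field $\Pi\otimes\bar\phi$ is odd and integrable. The following criterion involves no iterated integrals.

\begin{lemma}\label{lem:key}
The convergence \eqref{eq:IP} holds under $P$ if the two conditions below are met.
\begin{enumerate}[(1)]
\item \textbf{Bounds at every scale.} There is $C<\infty$ such that, for all $n\ge1$ and $0<\de\le\sqrt n$, some potential $\phi$ satisfies
\[
m_n\big(c_\de(\chi-\mD\phi)\big)\le C,\qquad
E\beta_\de(\phi)\le Cn\de^{-2},\qquad
E\nu_{\de^2}(U^\phi)\le Cn\de^{-2}.
\]
\item \textbf{Smallness at the diffusive scale.} There are potentials $\phi$, depending on $n$, such that
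\[
m_n\big(c_{\sqrt n}(\chi-\mD\phi)\big)\to0,\qquad
\sup_{t\le n}\frac{|\phi(\om_t)|}{\sqrt n}\xrightarrow{\,P\,}0,\qquad
\sup_{t\le n}\frac{|U^\phi_t|}{n}\xrightarrow{\,P\,}0.
\]
\end{enumerate}
\end{lemma}

The proof comes at the end of the section, after some preparations. Directly from the definition,
\[
\nu_{a+a'}(\Xi+\Xi')\le\nu_a(\Xi)+\nu_{a'}(\Xi'),\qquad
\mathbf 1_{\{\|\Xi\|_\infty>a\}}\le\nu_a(\Xi)\le a^{-1}\var{\Xi}{1}.
\]
Summing $|z|^q\le q\int_0^1a^{q-1}\mathbf 1_{\{|z|>a\}}\,\md a+|z|^q\mathbf 1_{\{|z|>1\}}$ over a partition gives
\begin{equation}\label{eq:layer}
\var{\Xi}{q}^q\le q\int_0^1a^{q-1}\nu_a(\Xi)\,\md a+\|\Xi\|_\infty^q\,\nu_1(\Xi).
\end{equation}

\begin{lemma}[Counting oscillations]\label{lem:count}
Let $Z=N+A$, where $N$ is a square integrable martingale with $N_0=0$ and $A$ is adapted and of finite variation. Let $Y$ be an adapted step process, and let all these processes be c\`adl\`ag. For $a,\de>0$ and $K=\de^{-2}E|N_n|^2+\de^{-1}E\var{A}{1}$,
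\[
E\nu_{3\de}(Z)\le K,\qquad E\nu_{6a\de}\big(I(Y,Z)\big)\le E\nu_a(Y)+2K.
\]
For $Z=S^F$, decomposed as in \eqref{eq:comp}, we have $K=n\de^{-2}m_n(c_\de(F))$.
\end{lemma}

\begin{proof}
Let $\zeta_0=0$ and $\zeta_{j+1}=\inf\{t>\zeta_j:|N_{\zeta_j,t}|>\de\}$. If $(s,t]$ contains no $\zeta_j$, then $|N_{s,t}|\le2\de$. Hence
\[
\de^2\nu_{2\de}(N)\le\sum_j|N_{\zeta_j\wedge n,\,\zeta_{j+1}\wedge n}|^2.
\]
The right side has mean at most $E|N_n|^2$, by orthogonality of martingale increments. Adding $\nu_\de(A)\le\de^{-1}\var{A}{1}$ gives the first bound.

Now define the $\zeta_j$ with $Y$ and $a$ in place of $N$ and $\de$. Since $Y$ is a step process, at most $\nu_a(Y)$ of them lie in $(0,n]$. Put $H_u=Y_{\zeta_j,u}$ for $\zeta_j\le u<\zeta_{j+1}$, and $Z'=a^{-1}\int_0^\cdot H_{u-}\otimes\md Z_u$. As $|H|\le a$, the It\^o isometry and the first bound give $E\nu_{3\de}(Z')\le K$. If $(s,t]$ contains no $\zeta_j$, then
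\[
I_{s,t}(Y,Z)=aZ'_{s,t}-H_s\otimes Z_{s,t}.
\]
Therefore $\nu_{6a\de}(I(Y,Z))\le\nu_a(Y)+\nu_{3\de}(Z')+\nu_{3\de}(Z)$.
\end{proof}

We use two classical limit theorems, both for the ordinary Skorohod topology.
\begin{enumerate}[(a)]
\item \emph{Martingale central limit theorem} \cite[Theorem~7.1.4]{EK}. Let $M^n$ be martingales starting at $0$. If, for every $t$, $[M^n]_t\to t\Sigma^2$ in probability and $E\sup_{u\le t}|M^n_u-M^n_{u-}|\to0$, then $M^n\Rightarrow B$.
\item \emph{Convergence of It\^o integrals} \cite[Theorem~2.2]{KP}. Let $Y^n$ be adapted and c\`adl\`ag. Let $Z^n=N^n+A^n$ be as in Lemma~\ref{lem:count}, on $[0,1]$, with $E|N^n_1|^2+E\var{A^n}{1}$ bounded. If $(Y^n,Z^n)\Rightarrow(Y,Z)$, then $(Y^n,\int_0^\cdot Y^n_-\otimes\md Z^n)\Rightarrow(Y,\int_0^\cdot Y_-\otimes\md Z)$.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
\textbf{Step 1: summation by parts.} For a potential $\phi$, put $G=\chi-\mD\phi$ and $Z=S^{\Phi+G}=M+S^G$. Then
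\begin{equation}\label{eq:first}
X_{s,t}=Z_{s,t}+\phi(\om_t)-\phi(\om_s).
\end{equation}
At a jump time $u>s$, the product $X_{s,u}\otimes\phi(\om_u)$ changes by
\[
X_{s,u-}\otimes\big(\phi(\om_u)-\phi(\om_{u-})\big)+(X_u-X_{u-})\otimes\phi(\om_u).
\]
Sum over $u\in(s,t]$ and use $\phi(\tau_x\om)=(\bar\phi+\frac12\mD\phi)(\om,x)$. With $Q=S^{\Pi\otimes\mD\phi}$, this gives
\begin{equation}\label{eq:second}
\X_{s,t}=I_{s,t}(X,Z)+X_{s,t}\otimes\phi(\om_t)-U^\phi_{s,t}-\tfrac12Q_{s,t}.
\end{equation}
Moreover, by \eqref{eq:comp} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Q}
E\var{Q-S^{\Pi\otimes\chi}}{1}=ES_n^{|\Pi||G|}\le n\,m_n(b|\Pi|^2)^{1/2}\,m_n(b|G|^2)^{1/2}.
\end{equation}

\textbf{Step 2: the limit.} Take $\phi$ from (2), and rescale $M$ and $Z$ like $X$. Since $[M]=S^{\Phi\otimes\Phi}$, Lemma~\ref{lem:erg}(ii) shows that, almost surely, $[M^n]_t\to t\Sigma^2$ and the largest jump of $M^n$ up to time $t$ tends to $0$. That jump is bounded in $L^2$, because its square is at most the trace of $[M^n]_t$. So it tends to $0$ in $L^1$, and $M^n\Rightarrow B$ by (a).

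Decompose $Z^n-M^n$ by \eqref{eq:comp}. The second moment of the martingale part at time $1$ and the mean total variation of the drift add up to $m_n(c_{\sqrt n}(G))$, which tends to $0$. By Doob's inequality, $Z^n-M^n\to0$ uniformly in probability. The same holds for $X^n-Z^n$ by \eqref{eq:first}. Thus (a) and (b) give
\[
\big(X^n,I_{0,\cdot}(X^n,Z^n)\big)\Rightarrow\big(B,I_{0,\cdot}(B,B)\big).
\]
After division by $n$, the second and third terms on the right of \eqref{eq:second} vanish uniformly in probability, by (2). By \eqref{eq:Q}, Lemma~\ref{lem:erg}(ii) and \eqref{eq:Gamma}, $-Q_{nt}/(2n)\to t\Gamma$ in the same sense. Hence, in the ordinary Skorohod topology,
\begin{equation}\label{eq:unif}
(X^n_t,\X^n_{0,t})_{t\le1}\Rightarrow\big(B_t,I_{0,t}(B,B)+t\Gamma\big)_{t\le1}.
\end{equation}

\textbf{Step 3: the variation norms.} Let $\de\le\sqrt n$ and take $\phi$ from (1). If $(s,t]$ contains no jump, then $X_{s,t}$ and $\X_{s,t}$ vanish. If it contains jumps, but none of those counted by $\beta_\de(\phi)$, then $|\phi(\om_s)|\vee|\phi(\om_t)|\le\de$. So \eqref{eq:first} and \eqref{eq:second} imply
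\begin{align*}
\nu_{5\de}(X)&\le\beta_\de(\phi)+\nu_{3\de}(Z),\\
\nu_{37\de^2}(\X)&\le\beta_\de(\phi)+\nu_{30\de^2}\big(I(X,Z)\big)+\nu_{5\de}(X)+\nu_{\de^2}(U^\phi)+\de^{-2}\var{Q}{1}.
\end{align*}
Since $b\Phi=0$, we have $c_\de(\Phi+G)\le2b|\Phi|^2+2c_\de(G)$. By (1), \eqref{eq:Q} and Lemma~\ref{lem:count} with $a=5\de$, every term on the right has mean $O(n\de^{-2})$. After rescaling, there is $C'<\infty$ with
\[
E\nu_a(X^n)\le C'a^{-2},\qquad E\nu_a(\X^n)\le C'a^{-1}\qquad(0<a\le1,\ n\ge1).
\]
The norms $\|X^n\|_\infty$ and $\|\X^n\|_\infty$ are tight by \eqref{eq:unif} and \eqref{eq:chen}. By \eqref{eq:layer}, the sequence
$V_n=\var{X^n}{q}+\var{\X^n}{q/2}$ is therefore tight for every $q>2$.

\textbf{Step 4: interpolation.} Fix $2<q<p$. Every subsequence has a further subsequence along which $(X^n,\X^n_{0,\cdot},V_n)$ converges in law. By Skorohod's representation we may assume that it converges almost surely. The limit in \eqref{eq:unif} is continuous, so the paths converge uniformly, and by \eqref{eq:chen} $\X^n$ converges uniformly in both time variables. Also $\sup_nV_n<\infty$, and this bound passes to the variation norms of the limit. Apply
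\[
\var{\Xi}{r'}^{r'}\le\|\Xi\|_\infty^{r'-r}\var{\Xi}{r}^r
\]
to the differences from the limit, with $(r,r')=(q,p)$ at the first level and $(q/2,p/2)$ at the second. The distance \eqref{eq:dist} to the limit then tends to $0$ almost surely, which proves \eqref{eq:IP}.
\end{proof}

\section{The annealed setting: bounded potentials}\label{sec:ann}

In this section we prove Theorem~\ref{thm:ann}. All the required estimates come from the next proposition. For functions with values in a given Euclidean space, let $\cK_\de=\{\mD\psi:|\psi|\le\de\}$.

\begin{proposition}[Projection on bounded potentials]\label{prop:bounded}
Let $F\in L^2(\pi)$ be odd and let $\de>0$. There is a function $\phi$ with $|\phi|\le\de$ and
\[
\EE\,c_\de(F-\mD\phi)\le\|F\|\dist(F,\cK_\de)\le\|F\|^2.
\]
\end{proposition}

\begin{proof}
The set $\{|\psi|\le\de\}$ is convex and weakly compact in $L^2(\mu\,\md\PP)$, and $\mD$ is a bounded operator from this space to $L^2(\pi)$. So $\cK_\de$ is convex and closed. Let $\mD\phi$ be its nearest point to $F$, with $|\phi|\le\de$, and put $G=F-\mD\phi$. Then
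\[
\langle G,\mD\psi\rangle\le\langle G,\mD\phi\rangle\qquad\text{whenever }|\psi|\le\de.
\]
Choose $\psi=-\de\,bG/|bG|$, with $0/0=0$. By \eqref{eq:ibp}, the left side equals $2\de\,\EE|bG|$. Hence
\[
\EE\,c_\de(G)\le\|G\|^2+\langle G,\mD\phi\rangle=\langle G,F\rangle\le\|F\|\,\|G\|.
\]
Finally, $\|G\|=\dist(F,\cK_\de)\le\|F\|$, since $0\in\cK_\de$.
\end{proof}

The increments of $S^F$ and $S^{F-\mD\phi}$ differ by at most $2\de$. Under either law, Lemma~\ref{lem:count} therefore gives
\begin{equation}\label{eq:odd}
E\nu_{5\de}(S^F)\le n\de^{-2}\,m_n\big(c_\de(F-\mD\phi)\big).
\end{equation}
Under the annealed law $m_n=\EE$. Thus, for every odd $F\in L^2(\pi)$ and every $a>0$,
\begin{equation}\label{eq:oddann}
\EE_0\,\nu_a(S^F)\le25\,n\,a^{-2}\|F\|^2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ann}]
We check the conditions of Lemma~\ref{lem:key}. Let $\phi_\de$ be given by Proposition~\ref{prop:bounded} for $F=\chi$, and let $r(\de)=\EE\,c_\de(\chi-\mD\phi_\de)$. Then $r(\de)\le\|\chi\|^2$ and $\beta_\de(\phi_\de)=0$. The odd field $\Pi\otimes\bar\phi_\de$ has norm at most $\de\|\Pi\|$, so by \eqref{eq:oddann}
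\begin{equation}\label{eq:flux}
\EE_0\,\nu_a(U^{\phi_\de})\le25\,n\,a^{-2}\de^2\|\Pi\|^2.
\end{equation}
With $a=\de^2$, this proves (1).

As $\chi$ is a limit of gradients of bounded functions, $r(\de)\to0$ when $\de\to\infty$. Choose $\ve_n\in(0,1]$ tending to $0$ so slowly that $r(\ve_n\sqrt n)/\ve_n\to0$, and take $\phi=\phi_{\ve_n\sqrt n}$. The first quantity in (2) is at most $r(\ve_n\sqrt n)/\ve_n$, and the second is at most $\ve_n$. By \eqref{eq:flux} with $a=\alpha n$, the third exceeds a given $\alpha>0$ with probability at most $25\alpha^{-2}\ve_n^2\|\Pi\|^2$. This proves (2).
\end{proof}

\section{The quenched setting: a stationary potential}\label{sec:que}

\begin{proof}[Proof of Theorem~\ref{thm:que}]
We apply Lemma~\ref{lem:key} with the potential $\phi$ of Condition~\ref{cond} at every scale, so that the cost terms vanish. The fields $W(\om,x)=|\phi(\om)|^2+|\phi(\tau_x\om)|^2$ and $|\Pi||\bar\phi|$ are in $L^1(\pi)$, and
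\[
\beta_\de(\phi)\le\de^{-2}S^W_n,\qquad \nu_{\de^2}(U^\phi)\le\de^{-2}S_n^{|\Pi||\bar\phi|}.
\]
Both sums have quenched mean $O(n)$, by \eqref{eq:comp} and Lemma~\ref{lem:erg}(iii). This proves (1).

For (2) we use Lemma~\ref{lem:erg}(ii) twice. First, $\sup_{t\le n}|\phi(\om_t)|^2$ is at most $|\phi(\om)|^2$ plus the largest jump of $S^W$ on $[0,n]$, and so it is almost surely $o(n)$. Second, $\pi(\Pi\otimes\bar\phi)=0$ because the field is odd, and so $\sup_{t\le n}|U^\phi_t|=o(n)$ almost surely.
\end{proof}

The two theorems of \cite{BBOS} are now proved.

\section{The quenched setting without a potential}\label{sec:free}

In this section we prove Theorem~\ref{thm:free}. Only Assumption~\ref{ass} is in force, and $m_n$ refers to $P_0^\om$. We project successively at the scales $2^k$. The errors at each step are bounded by the decrease of a squared norm, so they are summable, and this gives almost sure statements.

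Call a sequence $(f_k)$ in $L^1(\PP)$ \emph{negligible} if
\[
\lim_{k\to\infty}\ \sup_{n\ge4^k}|m_n(f_k)|=0\qquad\text{for $\PP$-a.e.\ }\om.
\]
A sequence with $\sum_k\EE|f_k|<\infty$ is negligible. Indeed, for $k\ge l$ we have $|m_n(f_k)|\le m_n(\sum_{j\ge l}|f_j|)$, and the right side tends to $\sum_{j\ge l}\EE|f_j|$ as $n\to\infty$.

\begin{proposition}\label{prop:iter}
There are potentials $\phi_k$, $k\ge1$, with $|\phi_k|\le2^{k+1}$ such that the sequence $c_{2^k}(\chi-\mD\phi_k)$ is negligible and $\sum_k4^{-k}\|\Pi\otimes\bar\phi_k\|^2<\infty$.
\end{proposition}

\begin{proof}
\textbf{Step 1: construction.} Let $G_0=\chi$. Given $G_{k-1}$, put $w_k=b|G_{k-1}|^2+b|\Pi|^2$, and let $\eta_k$ minimize
\[
\|G_{k-1}-\mD\eta\|^2+4^{-k}\,\EE\big[w_k|\eta|^2\big]\qquad\text{over }|\eta|\le2^k.
\]
A minimizer exists: since $w_k\ge\mu$, this is a continuous convex functional on a weakly compact convex subset of $L^2(w_k\,\md\PP)$. Set
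\[
\phi_k=\eta_1+\dots+\eta_k,\qquad G_k=G_{k-1}-\mD\eta_k=\chi-\mD\phi_k.
\]
Let $\xi_k=-2bG_k-4^{-k}w_k\eta_k$. By \eqref{eq:ibp}, the first order condition for the minimum reads $\EE[\xi_k\cdot(\psi-\eta_k)]\le0$ for all $|\psi|\le2^k$. The choice $\psi=2^k\xi_k/|\xi_k|$ forces $\xi_k\cdot\eta_k=2^k|\xi_k|$ almost surely. Consequently
\begin{equation}\label{eq:h}
h_k:=-2\eta_k\cdot bG_k=2^k|\xi_k|+4^{-k}w_k|\eta_k|^2\ge0
\end{equation}
and
\begin{equation}\label{eq:drift}
2^{k+1}|bG_k|\le2^k|\xi_k|+2^{-k}w_k|\eta_k|\le h_k+\sqrt{w_kh_k}.
\end{equation}
By \eqref{eq:ibp}, $\langle G_k,\mD\eta_k\rangle=\EE h_k$. So we can define $a_k\ge0$ by
\[
a_k^2=\|\mD\eta_k\|^2+2\,\EE h_k=\|G_{k-1}\|^2-\|G_k\|^2.
\]
It follows that $\sum_ka_k^2\le\|\chi\|^2$, that $\|G_k\|\le\|\chi\|$, and that $(h_k)$ is negligible. As $\EE w_k$ is bounded, \eqref{eq:drift} gives $2^k\EE|bG_k|\to0$. For any bounded $\psi$ we thus obtain from \eqref{eq:ibp}
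\[
\|G_k\|^2=\langle G_k,\chi-\mD\psi\rangle-2\,\EE[(\psi-\phi_k)\cdot bG_k]\le\|\chi\|\,\|\chi-\mD\psi\|+o(1).
\]
Hence $\|G_k\|\to0$.

\textbf{Step 2: a pointwise energy inequality.} Define the odd scalar fields $F_k=\sum_{j=1}^kG_j\cdot\bar\eta_j$. Since $\mD\eta_k(\om,x)=2\bar\eta_k(\om,x)-2\eta_k(\om)$,
\[
b|G_{k-1}|^2\ge b|G_k|^2+2b(G_k\cdot\mD\eta_k)=b|G_k|^2+4b(G_k\cdot\bar\eta_k)+2h_k.
\]
As $h_k\ge0$, summation gives
\begin{equation}\label{eq:mono}
b|G_k|^2\le b|G_l|^2+4bF_l-4bF_k\qquad(k\ge l).
\end{equation}
By convexity, flip invariance and \eqref{eq:h},
\[
\|G_{j-1}\cdot\bar\eta_j\|^2+\|\Pi\otimes\bar\eta_j\|^2\le\EE\big[w_j|\eta_j|^2\big]\le4^ja_j^2.
\]
Also $\|\mD\eta_j\cdot\bar\eta_j\|\le2^ja_j$. Therefore
\[
2^{-k}\big(\|F_k\|+\|\Pi\otimes\bar\phi_k\|\big)\le3\sum_{j=1}^k2^{j-k}a_j.
\]
The right side is the convolution of an $\ell^2$ sequence with an $\ell^1$ sequence, so
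\begin{equation}\label{eq:sum}
\sum_k4^{-k}\big(\|F_k\|^2+\|\Pi\otimes\bar\phi_k\|^2\big)<\infty.
\end{equation}

\textbf{Step 3: the cost is negligible.} Fix a rational $\ve>0$. Proposition~\ref{prop:bounded}, applied to $F_k$ with $\de=\ve4^k$, gives $\psi_k$ with
\[
|\psi_k|\le\ve4^k,\qquad \EE|b(F_k-\mD\psi_k)|\le\ve^{-1}4^{-k}\|F_k\|^2.
\]
By \eqref{eq:sum}, the sequence $b(F_k-\mD\psi_k)$ is negligible. For $n\ge4^k$, \eqref{eq:comp} gives
\[
|m_n(b\mD\psi_k)|=n^{-1}\big|E_0^\om\psi_k(\om_n)-\psi_k(\om)\big|\le2\ve.
\]
As $\ve$ is arbitrary, $(bF_k)$ is negligible. Now fix $l$ in \eqref{eq:mono}. By Lemma~\ref{lem:erg}(iii) and $\pi(F_l)=0$, almost surely
\[
\limsup_{k\to\infty}\ \sup_{n\ge4^k}m_n(b|G_k|^2)\le\EE\big[b|G_l|^2+4bF_l\big]=\|G_l\|^2.
\]
Letting $l\to\infty$ shows that $(b|G_k|^2)$ is negligible. In particular, $\sup_{n\ge4^k}m_n(w_k)$ is almost surely bounded in $k$. By \eqref{eq:drift},
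\[
m_n(2^k|bG_k|)\le m_n(h_k)+m_n(w_k)^{1/2}m_n(h_k)^{1/2},
\]
so $(2^k|bG_k|)$ is negligible as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Take $\phi_k$ from Proposition~\ref{prop:iter}. Apply Proposition~\ref{prop:bounded} to $F=2^{-k}\Pi\otimes\bar\phi_k$ with $\de=2^k$, and call the resulting cost $g_k$. Then $\sum_k\EE g_k<\infty$, so $(g_k)$ is negligible. For almost every $\om$, the numbers
\[
r_k=\sup_{n\ge4^k}m_n\big(c_{2^k}(\chi-\mD\phi_k)+g_k\big)
\]
are therefore finite and tend to $0$. For $n\ge4^k$ and $\de\ge2^k$, the definition of the cost and \eqref{eq:odd} give
\begin{equation}\label{eq:final}
m_n\big(c_\de(\chi-\mD\phi_k)\big)\le\de2^{-k}r_k,\qquad
E_0^\om\nu_{5\cdot4^k}(U^{\phi_k})\le n4^{-k}r_k.
\end{equation}

We check condition (1) of Lemma~\ref{lem:key}. If $\de<8$, take $\phi=0$. Otherwise take $\phi=\phi_k$ with $2^{k+2}\le\de<2^{k+3}$. Then $\beta_\de(\phi)=0$ and $n\ge\de^2\ge5\cdot4^k$, so \eqref{eq:final} gives the other two bounds with $C=64\sup_kr_k$.

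For (2), take $\phi=\phi_k$ with $k=k(n)$ chosen so that $n4^{-k}\to\infty$, but so slowly that $n4^{-k}r_k\to0$. Then $\sup|\phi_k|=o(\sqrt n)$. By \eqref{eq:final}, the cost term tends to $0$, and $\sup_{t\le n}|U^{\phi_k}_t|\le5\cdot4^k=o(n)$ with probability tending to $1$.
\end{proof}

\appendix
\section{Ergodic theorems along the walk}

The following facts are standard; compare \cite{DFGW,Bi}. We include a proof that covers finite clusters and periodic environments.

\begin{lemma}\label{lem:erg}
Suppose that Assumption~\ref{ass} holds.
\begin{enumerate}[(i)]
\item Under $\PP_0$ the walk does not explode, and $\om_t$ has law $\PP$ for every $t$.
\item For $F\in L^1(\pi)$, $\PP_0$-almost surely $\sup_{t\le n}|S^F_t-t\pi(F)|=o(n)$. In particular, the largest jump of $S^F$ on $[0,n]$ is $o(n)$.
\item For $f\in L^1(\PP)$ and $\PP$-a.e.\ $\om$, $\ n^{-1}E_0^\om\int_0^nf(\om_s)\,\md s\to\EE f$.
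\end{enumerate}
\end{lemma}

\begin{proof}
By flip invariance, the finite measure $\mu\,\md\PP$ is invariant for the environment seen at successive jumps. By Poincar\'e recurrence, the mean holding times $1/\mu$ have an infinite sum along this chain, which excludes explosion. The transition probabilities of $X$ are symmetric, so $P_0^\om(X_t=x)=P_0^{\tau_x\om}(X_t=-x)$. Together with the stationarity of $\mathbb P$, this gives for $f\ge0$
\[
\EE_0f(\om_t)=\sum_x\EE\big[f(\om)P_0^\om(X_t=-x)\big]=\EE f,
\]
which proves (i).

By (i) and the Markov property, the shift $(\om,X)\mapsto(\om_1,X_{1+\cdot}-X_1)$ preserves $\PP_0$. To see that it is ergodic, let $A$ be an invariant event and $h(\om)=P_0^\om(A)$. By the Markov property and martingale convergence, $h(\om_k)\to\mathbf 1_A$ in $L^1(\PP_0)$. But $\EE_0|h(\om_k)-\mathbf 1_A|$ does not depend on $k$, so $h(\om)=h(\om_1)=\mathbf 1_A$ almost surely. Every point of $\cC_\infty$ is a possible value of $X_1$. Hence $h$ agrees $\PP$-a.s.\ with the translation invariant function $\sup_{x\in\cC_\infty(\om)}h(\tau_x\om)$, which is $\mathbb P$-a.s.\ constant. Thus $A$ is trivial.

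In (ii) and (iii) we may take $F$ and $f$ real and nonnegative. By monotonicity in time, it then suffices to compute the limits of the averages along integers. Birkhoff's theorem and $\EE_0S_1^F=\pi(F)$ give $S_t^F/t\to\pi(F)$ almost surely, which implies (ii). Hopf's ergodic theorem \cite{Kr} states that, for a Markov kernel $R$ with an ergodic invariant probability and an integrable $g$, the Ces\`aro means of $R^kg$ converge almost everywhere to the mean of $g$. Applied to $Rg(\om)=E_0^\om g(\om_1)$ and $g(\om)=E_0^\om\int_0^1f(\om_s)\,\md s$, it gives (iii).
\end{proof}

\end{document}
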